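\documentclass{amsart}
\usepackage{amsfonts,amssymb}
\usepackage{hyperref}

\newcommand{\del}{\partial}
\newcommand{\lap}{\triangle}
\newcommand{\inv}{^{-1}}
\newcommand{\transpose}{^{\mathrm t}}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}
\newcommand{\grad}{\nabla}
\newcommand{\gradt}{\grad\transpose}
\newcommand{\divergence}{\grad\cdot}
\newcommand{\curl}{\grad\times}
\newcommand{\E}{\boldsymbol{\mathrm{E}}}
\newcommand{\lhp}{\boldsymbol{\mathrm{P}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\twist}[2]{\langle #1\rangle_{#2}}

\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
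\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\begin{document}

\title{A three dimensional Yudovich theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove local existence and uniqueness for the three dimensional Euler equations (with periodic boundary conditions) in a class which contains all bounded planar vorticities, and which requires neither a symmetry nor a Lipschitz velocity. The initial vorticity need only be bounded and satisfy $|\omega_0(x)\times\omega_0(y)|\leqs C|x-y|^\alpha$ for some $\alpha>0$. We estimate this cross product along two independent stochastic flows, with constants that do not involve the viscosity. Thus the Navier-Stokes solutions exist on the same time interval, and we show that their vorticities converge strongly as $\nu\to0$. Finally we show that no weaker modulus of continuity can replace $|x-y|^\alpha$, and that our existence time has the correct order as $\alpha\to0$.
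\end{abstract}
\maketitle

\section{Introduction}

The velocity $u$ of an incompressible fluid with viscosity $\nu\geqs0$ satisfies
\begin{gather}
\label{e:ns} \del_t u+(u\cdot\grad)u-\nu\lap u+\grad p=0\\
\label{e:div} \divergence u=0.
\end{gather}
These are the Euler equations if $\nu=0$, and the Navier-Stokes equations otherwise. The vorticity $\omega=\curl u$ then evolves according to
\begin{equation}
\label{e:vort} \del_t\omega+(u\cdot\grad)\omega-\nu\lap\omega=(\omega\cdot\grad)u.
\end{equation}

For planar flows the stretching term on the right of \eqref{e:vort} vanishes. Yudovich~\cite{yud63} used this to prove that every bounded initial vorticity gives rise to a unique solution of the Euler equations with bounded vorticity. The velocity of such a solution is in general not Lipschitz. The uniqueness half of his theorem is true in every dimension~\cite{yud95}. The existence half has been missing in three dimensions, where a bound on $\omega$ does not bound $\grad u$, and so appears to give no control of the stretching term. Some extra hypothesis is needed, since the equations are ill posed for general bounded vorticity~\cite{em} (see also~\cite{bl}). We are interested in finding a hypothesis which is vacuous for planar flows, and under which existence holds in three dimensions.

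The existence theorems known to us are of two kinds. Those of the first kind produce a Lipschitz velocity. They include the classical theorem for H\"older continuous vorticity~\cite{licht}, and its endpoint version in the Besov space $B^1_{\infty,1}$~\cite{pp}. Discontinuous vorticities were treated by Gamblin and Saint Raymond~\cite{gsr}, who extended Chemin's striated regularity~\cite{cheminbook} to three dimensional vortex patches with $C^{1,\alpha}$ boundary. Danchin~\cite{danchin99} obtained the corresponding estimates uniformly in the viscosity. In these works it is regularity in two independent directions that keeps $\grad u$ bounded. This already excludes a vortex tube with a square cross section.

Theorems of the second kind allow a non-Lipschitz velocity, but impose an exact symmetry which reduces \eqref{e:vort} to a scalar transport equation. This is the case for axisymmetric flows without swirl~\cite{uy,danchin07}, and for helical flows without swirl~\cite{et}. We are not aware of an earlier existence theorem for bounded vorticity which dispenses with both the symmetry and the Lipschitz bound.\smallskip

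In this paper we prove such a theorem. Apart from boundedness, our only assumption on the initial vorticity is that for some $\alpha>0$
\begin{equation}
\label{e:cond} |\omega_0(x)\times\omega_0(y)|\leqs C|x-y|^\alpha.
\end{equation}
The left hand side vanishes for planar flows, and \eqref{e:cond} also holds whenever $\omega_0\in C^\alpha$. Thus the data of \cite{yud63} and of \cite{licht} are both covered, as are curved or knotted vortex tubes with an arbitrary measurable cross section. We also show that \eqref{e:cond} is the right condition, in the sense that existence fails if $|x-y|^\alpha$ is replaced by any modulus of continuity which is not H\"older.

Our approach comes from the work of Iyer~\cite{iyer}, and of Constantin and Iyer~\cite{ci}. They write the Navier-Stokes equations as
\begin{equation}
\label{e:sns} dX=u\,dt+\sqrt{2\nu}\,dB,\qquad A=X\inv,\qquad u=\E\lhp\left[(\gradt A)(u_0\circ A)\right],
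\end{equation}
where $B$ is a Wiener process and $\lhp$ is the Leray-Hodge projection. Two observations lead in \cite{iyer} to H\"older estimates that are uniform in $\nu$. The first is that the noise is constant in space. Inviscid estimates on trajectories can therefore be carried out path by path, and the viscosity enters only as a displacement of size $\sqrt{\nu t}$. The second is that $\lhp$ annihilates gradients, which lets one exchange a dangerous derivative for a harmless one.

For our data $\grad X$ is not bounded uniformly in $\nu$, so the contraction argument of \cite{iyer} is unavailable. We apply the two observations to the quantity $\omega(x)\times\omega(y)$ instead. The second shows that this quantity controls the derivative of $u$ in the direction of $\omega$, even though $\grad u$ may be unbounded. The first lets us propagate it. As it is quadratic in $\omega$, we follow it along two independent copies of the stochastic flow. At separation $r$, the two vorticity vectors are stretched (up to an acceptable error) by the same trace free matrix, which has size $\log(1/r)$. This multiplies their cross product by at most $r^{-Ct}$, and we pay for that by letting the exponent in \eqref{e:cond} decrease with time.

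Several other ideas are borrowed. That alignment of the vorticity depletes stretching is due to Constantin and Fefferman~\cite{cf}, and was developed in \cite{cfm,bb}. In those papers alignment is \emph{assumed} throughout a time interval in order to rule out blow up. Here it is assumed only initially, and the work lies in showing that it persists. Estimates with a decreasing exponent go back to Bahouri and Chemin~\cite{bc}, and their steady flow underlies our counterexample. The $L^2$ stability estimate we use is that of Yudovich and Chemin~\cite{chemin96}. In two dimensions, strong convergence of the vorticity as $\nu\to0$ was proved in \cite{cde,ccs,nsw}, and as in \cite{ccs,nsw} we obtain it by comparing enstrophies.\smallskip

Section~\ref{s:results} fixes notation and states our results. Section~\ref{s:stretch} contains the bounds on the stretching term. We combine these with the stochastic flows in section~\ref{s:ns} to treat $\nu>0$, and pass to the limit $\nu\to0$ in section~\ref{s:euler}. The counterexample is in section~\ref{s:sharp}.

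\section{Notation and description of results}\label{s:results}

We work on $\T^3=\R^3/\Z^3$, and identify functions on $\T^3$ with periodic functions on $\R^3$. The distance on $\T^3$ is denoted by $d(x,y)$, and is always less than $1$. We write $\norm{\cdot}_p$ for the norm of $L^p(\T^3)$. The letter $C$ stands for an absolute constant whose value may vary, while numbered constants are absolute and fixed. For a bounded vector field $\omega$ we define
\begin{equation*}
\twist{\omega}{\alpha}=\operatorname*{ess\,sup}_{x,y\in\R^3}\frac{|\omega(x)\times\omega(y)|}{|x-y|^\alpha}.
\end{equation*}

\begin{defn}
A \emph{bounded vorticity solution} on $[0,T]$ is a periodic distributional solution $u\in C([0,T],L^2)$ of \eqref{e:ns}--\eqref{e:div}, with periodic pressure, such that $\curl u\in L^\infty(\T^3\times[0,T])$.
\end{defn}

Our main result is the following.

\begin{theorem}\label{t:exist}
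There are absolute constants $c_0,\Lambda,M>0$, with $c_0\Lambda\leqs\frac12$, for which the following holds. Let $\alpha\in(0,1)$ and $\Omega>0$. Let $u_0\in L^2$ be divergence free, and suppose that $\omega_0=\curl u_0$ satisfies
\begin{equation*}
\norm{\omega_0}_\infty\leqs\Omega\qquad\text{and}\qquad\twist{\omega_0}{\alpha}\leqs\Omega^2.
\end{equation*}
Set $T=c_0\alpha/\Omega$. Then for every $\nu\geqs0$ there is a unique bounded vorticity solution on $[0,T]$ with initial data $u_0$. If $\nu>0$ it is smooth for $t>0$. For all $t\in[0,T]$ we have $\norm{\omega(t)}_\infty\leqs2\Omega$, and for almost every $x,y$
\begin{equation}
\label{e:persist} |\omega(x,t)\times\omega(y,t)|\leqs M\Omega^2\left(|x-y|+\sqrt{\nu/\Omega}\right)^{\alpha-\Lambda\Omega t}.
\end{equation}
In particular, if $\nu=0$ then $\twist{\omega(t)}{\alpha-\Lambda\Omega t}\leqs M\Omega^2$.
\end{theorem}

To see which data are allowed, note that if $f$ is a bounded scalar function and $Z$ is a $C^\alpha$ vector field, then
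\begin{equation}
\label{e:fZ} |(fZ)(x)\times(fZ)(y)|\leqs\norm{f}_\infty^2\norm{Z}_\infty|Z(x)-Z(y)|.
\end{equation}
So Theorem~\ref{t:exist} applies to every vorticity of the form $fZ$, with no regularity at all imposed on $f$. Taking $f$ to be an indicator function gives vortex patches with arbitrary boundary.

For a concrete family, let $v$ be a planar flow with bounded vorticity $\zeta(x_1,x_2)$, and let $\Psi$ be a smooth diffeomorphism of $\T^3$ with Jacobian $1$. The field $u_0=\lhp[(\gradt\Psi\inv)(v\circ\Psi\inv)]$ has vorticity $(\zeta\,\del_3\Psi)\circ\Psi\inv$, which is of the above form and in general has no symmetry. Suppose $\Psi$ is the identity near a point where $v$ fails to be Lipschitz. Then $u_0-v$ is harmonic near that point, and so $u_0$ is not Lipschitz either.

We remark that Theorem~\ref{t:exist} does not contain all of the Lipschitz theory. For instance \cite{gsr} allows the vorticity to jump between non-parallel values across a smooth surface, and \eqref{e:cond} does not.

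Because the time $T$ does not depend on $\nu$, we can compare the viscous and inviscid solutions on all of $[0,T]$.

\begin{prop}\label{p:limit}
In the setting of Theorem~\ref{t:exist}, let $u_\nu$ be the solution with viscosity $\nu>0$ and $u$ the solution of the Euler equations. Then for $t\in[0,T]$
\begin{equation}
\label{e:rate} \norm{u_\nu(t)-u(t)}_2\leqs C\Omega\,(\nu t)^{(1-C_3\Omega t)/2},
\end{equation}
where $C_3$ is an absolute constant with $C_3\Omega T\leqs\frac12$. Further, as $\nu\to0$ we have $\omega_\nu\to\omega$ in $C([0,T],L^p)$ for every $p<\infty$.
\end{prop}

Theorem~\ref{t:exist} and Proposition~\ref{p:limit} are proved in section~\ref{s:euler}. Our last result, proved in section~\ref{s:sharp}, shows that the hypothesis and the existence time cannot be improved. By a \emph{modulus} we mean a continuous, increasing, concave function $\mu$ on $[0,\infty)$ with $\mu(0)=0$.

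\begin{theorem}\label{t:sharp}
Let $\mu$ be a modulus for which
\begin{equation*}
a=\liminf_{r\to0}\frac{\log\mu(r)}{\log r}<1.
\end{equation*}
There is a divergence free $u_0$ with $\norm{\omega_0}_\infty\leqs2$ and $|\omega_0(x)\times\omega_0(y)|\leqs\mu(|x-y|)$, such that the Euler equations have no bounded vorticity solution on $[0,T]$ with initial data $u_0$ for any
\begin{equation*}
T>\frac\pi2\log\frac1{1-a}.
\end{equation*}
\end{theorem}

Observe that $a=0$ exactly when $\mu(r)$ is not $O(r^\alpha)$ for any $\alpha>0$. Together with Theorem~\ref{t:exist}, this shows that \emph{a modulus for $\omega_0(x)\times\omega_0(y)$ guarantees local existence with bounded vorticity if and only if it is H\"older.}

Choosing $\mu(r)=\varepsilon r^\alpha$ with $\alpha\leqs\frac12$, we see that the lifespan can be at most $\pi\alpha$, however small $\twist{\omega_0}{\alpha}$ is. Thus, unlike its planar counterpart, Theorem~\ref{t:exist} is necessarily local in time, and $T$ depends correctly on $\alpha$.

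\section{The stretching term and bounds.}\label{s:stretch}

Time plays no role in this section. We let $u$ be a divergence free field of mean zero with bounded vorticity $\omega$, and write
\begin{equation*}
S=(\omega\cdot\grad)u,\qquad F(x,y)=\omega(x)\times\omega(y),\qquad R(x,y)=S(x)\times\omega(y)+\omega(x)\times S(y).
\end{equation*}
The functions $S$ and $R$ will be the source terms for $\omega$ and $F$ respectively. Our aim is to bound both in terms of $F$.

Fix a smooth radial function $\varphi$, supported in an annulus, with $\sum_{j\geqs0}\varphi(2^{-j}k)=1$ for $|k|\geqs1$. Let $Q_j$ be the operator which multiplies the $k^\text{th}$ Fourier coefficient by $\varphi(2^{-j}k)$, so that $u=\sum_{j\geqs0}Q_ju$. We use the following standard facts (see \cite[Chapters 2 and 7]{bcd}). The operator $Q_j\lhp$ is convolution over $\R^3$ with $2^{3j}h(2^j\cdot)$, for a fixed matrix valued Schwartz function $h$. Further, for $s\geqs0$ and $2\leqs p<\infty$,
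\begin{gather}
\label{e:bern} 2^j\norm{Q_ju}_\infty+\norm{\grad Q_ju}_\infty\leqs C\norm{Q_j\omega}_\infty\leqs C\norm{\omega}_\infty\\
\label{e:heat} \norm{e^{s\lap}Q_jf}_\infty+2^{-j}\norm{\grad e^{s\lap}Q_jf}_\infty\leqs Ce^{-4^js/C}\norm{f}_\infty\\
\label{e:cz} \norm{u}_\infty\leqs C\norm{\omega}_\infty,\qquad\norm{\grad u}_p\leqs Cp\norm{\omega}_\infty.
\end{gather}
For $J\geqs0$ we let $G_J(x)$ be the matrix defined by
\begin{equation*}
G_J(x)z=\sum_{0\leqs j<J}(z\cdot\grad)Q_ju(x).
\end{equation*}
It is trace free, and $|G_J|\leqs CJ\norm{\omega}_\infty$ by \eqref{e:bern}.

The following identity plays the part of the `integration by parts' lemma of~\cite{iyer}.

\begin{lemma}\label{l:ibp}
For every constant vector $z$ we have $(z\cdot\grad)u=\lhp[\omega\times z]$.
\end{lemma}
\begin{proof}
Apply $\lhp$ to the identity $(z\cdot\grad)u=\omega\times z+\grad(u\cdot z)$. The left hand side is divergence free and so is unchanged, while the last term drops out.
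\end{proof}

\begin{cor}\label{c:dir}
Let $\beta\in(0,1)$ and $\ell\geqs0$, and suppose $|F(x,y)|\leqs M(|x-y|+\ell)^\beta$ almost everywhere. Then for almost every $y$, all $x$, all $j\geqs0$ and $m\in\{0,1\}$,
\begin{equation*}
\left|\grad_x^m\,(\omega(y)\cdot\grad)Q_ju(x)\right|\leqs CM2^{jm}\left(2^{-j}+|x-y|+\ell\right)^\beta.
\end{equation*}
If $\omega$ is continuous this holds for every $y$.
\end{cor}
\begin{proof}
Lemma~\ref{l:ibp} with $z=\omega(y)$ gives
\begin{equation*}
\grad_x^m\,(\omega(y)\cdot\grad)Q_ju(x)=2^{jm}\int_{\R^3}2^{3j}(\grad^mh)\big(2^j(x-x')\big)F(x',y)\,dx'.
\end{equation*}
Now use $|x'-y|+\ell\leqs(2^{-j}+|x-y|+\ell)(1+2^j|x-x'|)$ and the decay of $h$.
\end{proof}

In the viscous problem $\ell$ will be a diffusive length, below which we rely on parabolic smoothing instead of alignment. Given $\ell\in(0,1]$ we define the regularized distance
\begin{equation}
\label{e:rho} \rho(x,y)=\tfrac18\big(d(x,y)+\ell\big)\in\left[\tfrac\ell8,\tfrac14\right].
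\end{equation}
Given also $\beta\in(0,1)$ and $K\geqs1$, we set
\begin{equation}
\label{e:Phi} \Phi(r)=r^\beta\left(\frac1\beta+\log\frac Kr\right),\qquad0<r\leqs1.
\end{equation}
Since $\Phi'(r)=\beta r^{\beta-1}\log(K/r)$, the function $\Phi$ is increasing. On the other hand $\Phi(r)/r$ is decreasing. Hence for $r,r'\in(0,1]$ and $\Theta\geqs1$,
\begin{equation}
\label{e:doubling} r'\leqs\Theta r\implies\Phi(r')\leqs\Theta\,\Phi(r).
\end{equation}

\begin{prop}\label{p:stretch}
Let $\ell$, $\beta$, $K$ be as above and $M\geqs1$. Suppose $u$ is smooth and
\begin{equation*}
\norm{\omega}_\infty\leqs2,\qquad|F|\leqs M\rho^\beta,\qquad\norm{Q_j\omega}_\infty\leqs K\ell^{-2}2^{-j}\quad\text{for all }j\geqs0.
\end{equation*}
Then for all $J\geqs0$ and all $x,y$ we have
\begin{gather}
\label{e:tail} \norm{S-G_J\omega}_\infty\leqs CM\left(\beta\inv2^{-J\beta}+\Phi(\ell)\right)\\
\label{e:S} \norm{S}_\infty\leqs CM\,\Phi(1)\\
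\label{e:R} |R(x,y)|\leqs CM\,\Phi(\rho(x,y)).
\end{gather}
\end{prop}

\begin{proof}
We can bound $(\omega\cdot\grad)Q_ju$ either by Corollary~\ref{c:dir} with $x=y$, or by \eqref{e:bern}. Keeping the better of the two gives
\begin{equation*}
\norm{(\omega\cdot\grad)Q_ju}_\infty\leqs CM\left(2^{-j\beta}+\min\{\ell^\beta,K\ell^{-2}2^{-j}\}\right).
\end{equation*}
The sum of $2^{-j\beta}$ over $j\geqs J$ is at most $C\beta\inv2^{-J\beta}$. For the other term we split the sum at $2^j=K\ell^{-3}$, and find
\begin{equation*}
\sum_{j\geqs0}\min\{\ell^\beta,K\ell^{-2}2^{-j}\}\leqs\ell^\beta\left(1+\log_2(K\ell^{-3})\right)+2\ell\leqs C\Phi(\ell).
\end{equation*}
This proves \eqref{e:tail}, and \eqref{e:S} is the case $J=0$.

For \eqref{e:R}, we write $\rho=\rho(x,y)$ and pick representatives with $|x-y|=d(x,y)$. Choose $J$ so that $2^{-J}\leqs\rho<2^{1-J}$, and note that $J\leqs C\log(1/\rho)$. Since $\ell\leqs8\rho$, inequalities \eqref{e:tail} and \eqref{e:doubling} show
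\begin{equation}
\label{e:high} \norm{S-G_J\omega}_\infty\leqs CM\Phi(\rho).
\end{equation}
Next we apply Corollary~\ref{c:dir} with $m=1$ along the segment from $x$ to $y$. As $\rho<2^{-j}$ for $j<J$, we obtain
\begin{equation}
\label{e:low} \left|\big(G_J(y)-G_J(x)\big)\omega(y)\right|\leqs CM\rho\sum_{j<J}2^{j(1-\beta)}\leqs CMJ\rho^\beta\leqs CM\Phi(\rho).
\end{equation}
Thus both vectors are stretched by the single matrix $G=G_J(x)$, up to a small error. Precisely, \eqref{e:high}, \eqref{e:low} and $\norm{\omega}_\infty\leqs2$ give
\begin{equation*}
\left|R(x,y)-\big(G\omega(x)\big)\times\omega(y)-\omega(x)\times\big(G\omega(y)\big)\right|\leqs CM\Phi(\rho).
\end{equation*}

Finally, any $3\times3$ matrix $G$ and vectors $z,z'$ satisfy
\begin{equation*}
(Gz)\times z'+z\times(Gz')=(\operatorname{tr}G)\,z\times z'-G\transpose(z\times z').
\end{equation*}
(To see this, differentiate $\det(e^{sG}z,e^{sG}z',e^{sG}z'')$ at $s=0$.) Our matrix is trace free, so the two terms subtracted from $R$ add up to $-G\transpose F(x,y)$. This is bounded by $CJM\rho^\beta\leqs CM\Phi(\rho)$, and \eqref{e:R} follows.
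\end{proof}

\section{Local existence for the viscous problem.}\label{s:ns}

In this section we prove the bounds in Theorem~\ref{t:exist} for $\nu>0$. We first normalize the data. A Galilean change of frame makes the mean of $u_0$ vanish. Replacing $u(x,t)$ by $\Omega\inv u(x,t/\Omega)$, and $\nu$ by $\nu/\Omega$, makes $\Omega=1$. So in this section and the next we assume
\begin{equation}
\label{e:normal} \int_{\T^3}u_0=0,\qquad\norm{\omega_0}_\infty\leqs1,\qquad\twist{\omega_0}{\alpha}\leqs1.
\end{equation}
We fix $\nu>0$, and define $\rho$ by \eqref{e:rho} with
\begin{equation*}
\ell=\min\{\sqrt\nu,1\}.
\end{equation*}

By \eqref{e:cz} we have $u_0\in W^{1,4}$. The classical theory of mild solutions (the method of \cite{kato}, applied in the algebra $W^{1,4}$) provides a maximal time $T_\nu\in(0,\infty]$ and a solution $u\in C([0,T_\nu),W^{1,4})$ of mean zero, which is smooth for $t>0$. If $T_\nu$ is finite, then $\norm{u(t)}_\infty$ is unbounded as $t\to T_\nu$. The vorticity satisfies
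\begin{equation}
\label{e:duhamel} \omega(t)=e^{\nu t\lap}\omega_0+\int_0^te^{\nu(t-s)\lap}\,\curl(u\times\omega)(s)\,ds.
\end{equation}
We begin with two crude consequences of \eqref{e:duhamel}. Both depend badly on $\nu$, but this will do no harm.

\begin{lemma}\label{l:start}
For all sufficiently small $t>0$ we have $\norm{\omega(t)}_\infty\leqs\frac54$ and $|F(t)|\leqs8\rho^\alpha$.
\end{lemma}
\begin{proof}
For $s\leqs1$ the operator $\grad e^{s\lap}$ maps $L^4$ to $L^\infty$ with norm at most $Cs^{-7/8}$. Hence the integral in \eqref{e:duhamel} tends to zero uniformly as $t\to0$, which gives the first claim. If $B$ and $B'$ are independent Wiener processes in $\R^3$, then
\begin{equation*}
e^{\nu t\lap}\omega_0(x)\times e^{\nu t\lap}\omega_0(y)=\E\left[\omega_0(x+\sqrt{2\nu}B_t)\times\omega_0(y+\sqrt{2\nu}B'_t)\right].
\end{equation*}
By \eqref{e:normal} this is at most $d(x,y)^\alpha+C(\nu t)^{\alpha/2}$ in length. Thus $|F(t)|\leqs d^\alpha+o(1)$ uniformly as $t\to0$. Since $(d+\ell)^\alpha-d^\alpha$ has a positive lower bound for $d\leqs1$, we conclude that $|F(t)|\leqs(8\rho)^\alpha\leqs8\rho^\alpha$ for small $t$.
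\end{proof}

\begin{lemma}\label{l:smooth}
There is an absolute constant $C_1\geqs1$ such that if $0<t<\min\{1,T_\nu\}$ and $\norm{\omega}_\infty\leqs2$ on $[0,t]$, then
\begin{equation*}
\norm{Q_j\omega(t)}_\infty\leqs\frac{C_1}t\,\ell^{-2}2^{-j}\qquad\text{for all }j\geqs0.
\end{equation*}
\end{lemma}
\begin{proof}
By \eqref{e:cz} we have $\norm{u\times\omega}_\infty\leqs C$. Now \eqref{e:heat} and \eqref{e:duhamel} give
\begin{equation*}
\norm{Q_j\omega(t)}_\infty\leqs Ce^{-4^j\nu t/C}+C2^j\int_0^te^{-4^j\nu s/C}\,ds\leqs C2^{-j}\left(\frac1{\sqrt{\nu t}}+\frac1\nu\right),
\end{equation*}
and the lemma follows because $\nu\geqs\ell^2$ and $\ell,t\leqs1$.
\end{proof}

We now introduce the stochastic flows. Fix times $0<t_0<t<\min\{1,T_\nu\}$, points $x,y$, and independent Wiener processes $B,B'$. For $0\leqs\sigma\leqs t-t_0$ we define $A$ and $A'$ by
\begin{align*}
A_\sigma&=x-\int_0^\sigma u(A_\tau,t-\tau)\,d\tau+\sqrt{2\nu}B_\sigma\\
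A'_\sigma&=y-\int_0^\sigma u(A'_\tau,t-\tau)\,d\tau+\sqrt{2\nu}B'_\sigma.
\end{align*}
These are trajectories of two independent copies of the flow in \eqref{e:sns}, traced backwards from time $t$.

Since $u$ is smooth on $\T^3\times[t_0,t]$, It\^o's formula and \eqref{e:vort} show that $\omega(A_\sigma,t-\sigma)$ has drift $-S(A_\sigma,t-\sigma)$, and similarly for $A'$. By independence the two processes have no cross variation, and so their cross product has drift $-R(A_\sigma,A'_\sigma,t-\sigma)$. Taking expected values gives
\begin{gather}
\label{e:rep1} \omega(x,t)=\E\,\omega(A_{t-t_0},t_0)+\int_{t_0}^t\E\,S(A_{t-s},s)\,ds\\
\label{e:rep2} F(x,y,t)=\E\,F(A_{t-t_0},A'_{t-t_0},t_0)+\int_{t_0}^t\E\,R(A_{t-s},A'_{t-s},s)\,ds.
\end{gather}
The next lemma says that, measured with $\rho$, these trajectories separate no faster than inviscid ones.

\begin{lemma}\label{l:paths}
There are absolute constants $L,C_0\geqs1$, and a random variable $\Theta\geqs1$ with $\E\Theta\leqs C_0$, such that the following holds. If $\norm{\omega}_\infty\leqs2$ on $[t_0,t]$, then almost surely
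\begin{equation*}
\rho(A_\sigma,A'_\sigma)\leqs\Theta\,\rho(x,y)^{1-L\sigma}\qquad\text{for all }\sigma\in[0,t-t_0].
\end{equation*}
\end{lemma}
\begin{proof}
If $\rho(x',y')=r$, then \eqref{e:bern} gives
\begin{equation*}
|u(x')-u(y')|\leqs C\sum_{j\geqs0}\min\{8r,2^{-j}\}\leqs8L\,r\log\frac1r
\end{equation*}
for an absolute constant $L\geqs1$. We write $\rho=\rho(x,y)$ and $r_\sigma=\rho(A_\sigma,A'_\sigma)$, and set
\begin{equation*}
N=\min\Big\{1,\ \sqrt{2\nu}\sup_{\sigma\leqs1}|B_\sigma-B'_\sigma|\Big\}.
\end{equation*}
The noise does not depend on position, so it contributes at most $N$ to the distance on $\T^3$ between $A_\sigma$ and $A'_\sigma$. Hence along every path
\begin{equation*}
r_\sigma\leqs\rho+\frac N8+L\int_0^\sigma r_\tau\log\frac1{r_\tau}\,d\tau.
\end{equation*}
Now $N/8\leqs\rho N/\ell$, and $r\log(1/r)\leqs r\log(1/\rho)+\rho$ for all $r>0$. So with $\Theta=1+L+N/\ell$ we have
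\begin{equation*}
r_\sigma\leqs\Theta\rho+L\log\frac1\rho\int_0^\sigma r_\tau\,d\tau,
\end{equation*}
and Gronwall's lemma gives $r_\sigma\leqs\Theta\rho^{1-L\sigma}$. Finally $\E N\leqs\min\{1,C\sqrt\nu\}\leqs C\ell$, which bounds $\E\Theta$.
\end{proof}

We can now close the estimates.

\begin{prop}\label{p:apriori}
There are absolute constants $\Lambda,M\geqs1$ such that the following holds for every sufficiently small absolute constant $c_0$. Let $T=c_0\alpha$ and $\beta(t)=\alpha-\Lambda t$. Then $T_\nu>T$, and for all $t\in(0,T]$
\begin{equation}
\label{e:boot} \norm{\omega(t)}_\infty\leqs2\qquad\text{and}\qquad|F(t)|\leqs M\rho^{\beta(t)}.
\end{equation}
\end{prop}

\begin{proof}
Let $M=32C_0$. The constants $\Lambda>L$ and $c_0\leqs1/(2\Lambda)$ will be chosen below. Note that on $[0,T]$ we have $\beta\geqs\alpha/2$ and $Lt\leqs\frac12$.

Fix $t_0<\min\{T,T_\nu\}$ so that the conclusion of Lemma~\ref{l:start} holds on $(0,t_0]$. Let $t_*$ be the supremum of all times $t<\min\{T,T_\nu\}$ such that \eqref{e:boot} holds on $(0,t]$. Then $t_*\geqs t_0$. We claim that for $0<t<t_*$
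\begin{equation}
\label{e:improved} \norm{\omega(t)}_\infty\leqs\tfrac32\qquad\text{and}\qquad|F(t)|\leqs\tfrac12M\rho^{\beta(t)}.
\end{equation}
For $t\leqs t_0$ this follows from Lemma~\ref{l:start}, so let $t\in(t_0,t_*)$.

For $s\leqs t$, let $\Phi_s$ be the function \eqref{e:Phi} with $\beta=\beta(s)$ and $K=C_1/s$. By Lemma~\ref{l:smooth}, Proposition~\ref{p:stretch} applies to $u(s)$ with these parameters. We set
\begin{equation*}
g(s)=\frac2\alpha+\log\frac{C_1}s\qquad\text{and}\qquad\eta=2c_0+\int_0^{c_0}\log\frac{C_1}s\,ds.
\end{equation*}
Then $\Phi_s(1)\leqs g(s)$ and $\int_0^Tg\leqs\eta$. Further $\eta$ does not depend on $\alpha$, and tends to $0$ with $c_0$. From \eqref{e:rep1} and \eqref{e:S} we obtain
\begin{equation}
\label{e:one} \norm{\omega(t)}_\infty\leqs\tfrac54+CM\eta.
\end{equation}

Next fix $x,y$ and write $\rho=\rho(x,y)$. By Lemmas~\ref{l:start} and~\ref{l:paths}, the first term in \eqref{e:rep2} is bounded by
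\begin{equation*}
8\,\E\,\rho(A_{t-t_0},A'_{t-t_0})^\alpha\leqs8C_0\,\rho^{\alpha-Lt}\leqs\tfrac14M\rho^{\beta(t)}.
\end{equation*}
For the second term, \eqref{e:R}, Lemma~\ref{l:paths} and \eqref{e:doubling} give
\begin{equation*}
\E\left|R(A_{t-s},A'_{t-s},s)\right|\leqs CM\,\E\Theta\;\Phi_s\big(\rho^{1-L(t-s)}\big).
\end{equation*}
Since $\beta(s)<1$, we have
\begin{equation*}
\beta(s)\big(1-L(t-s)\big)\geqs\beta(t)+(\Lambda-L)(t-s),
\end{equation*}
and therefore
\begin{equation*}
\Phi_s\big(\rho^{1-L(t-s)}\big)\leqs\rho^{\beta(t)}\left(g(s)+\rho^{(\Lambda-L)(t-s)}\log\frac1\rho\right).
\end{equation*}
Here the decreasing exponent absorbs the logarithm. Indeed, the integral in $s$ of the last term in parentheses is at most $1/(\Lambda-L)$, whatever the value of $\rho$. Thus
\begin{equation}
\label{e:two} |F(x,y,t)|\leqs\left(\frac14+C\eta+\frac C{\Lambda-L}\right)M\rho^{\beta(t)}.
\end{equation}

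Let $C_2$ be the largest of the constants $C$ in \eqref{e:one} and \eqref{e:two}. It does not depend on $\nu$, $\alpha$, $\Lambda$ or $c_0$. We choose $\Lambda=L+8C_2$, and then $c_0\leqs1/(2\Lambda)$ so small that $C_2M\eta\leqs\frac18$. This proves \eqref{e:improved}.

As $\omega$ is continuous for $0<t<T_\nu$ and $\rho\geqs\ell/8$, the improved bounds \eqref{e:improved} force $t_*=\min\{T,T_\nu\}$. In particular, by \eqref{e:cz}, $u$ is bounded up to time $t_*$. Hence $T_\nu>T$, and by continuity \eqref{e:boot} holds on $(0,T]$.
\end{proof}

\section{Local existence for the Euler equations.}\label{s:euler}

We now let $\nu\to0$. The only additional tool needed for Theorem~\ref{t:exist} is the stability estimate of \cite{yud63,yud95,chemin96}, whose short proof we include.

\begin{lemma}\label{l:stable}
Let $u$ and $u'$ be bounded vorticity solutions with the same initial data, and with viscosities $\nu,\nu'\geqs0$. Suppose both vorticities are bounded by $2$. There is an absolute constant $C_3$ such that whenever $C_3t\leqs\frac12$,
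\begin{equation*}
\norm{u(t)-u'(t)}_2^2\leqs C\big(|\nu-\nu'|\,t\big)^{1-C_3t}.
\end{equation*}
\end{lemma}
\begin{proof}
The difference $w=u-u'$ has mean zero, and so $\norm{w}_\infty\leqs C$. It belongs to $L^\infty_tH^1$, its time derivative belongs to $L^\infty_tH^{-1}$, and
\begin{equation*}
\del_tw+(u\cdot\grad)w+(w\cdot\grad)u'+\grad q=\nu\lap w+(\nu-\nu')\lap u'.
\end{equation*}
Let $D=\norm{w}_2^2$. Testing with $w$ and using \eqref{e:cz}, we get for every $p\geqs2$
\begin{equation*}
D'\leqs C|\nu-\nu'|+2\norm{\grad u'}_p\norm{w}_\infty^{2/p}D^{1-1/p}\leqs C|\nu-\nu'|+CpD^{1-1/p}.
\end{equation*}
Given $0<\varepsilon\leqs e^{-2}$ we take $p=\log(1/\varepsilon)$. Then $D^{1-1/p}\leqs e(D+\varepsilon)$, and Gronwall's lemma yields
\begin{equation*}
D(t)\leqs\big(\varepsilon+C|\nu-\nu'|\,t\big)\,\varepsilon^{-C_3t}.
\end{equation*}
If $\nu=\nu'$ we let $\varepsilon\to0$. If $0<|\nu-\nu'|t\leqs e^{-2}$ we choose $\varepsilon=|\nu-\nu'|t$. If $|\nu-\nu'|t>e^{-2}$ the lemma follows from $D\leqs C$.
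\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:exist}]
Any two bounded vorticity solutions with the same data and viscosity can be rescaled so that both vorticities are bounded by $2$. Applying Lemma~\ref{l:stable} on successive time intervals then proves uniqueness.

For existence we assume \eqref{e:normal}, and decrease $c_0$ so that $C_3c_0\leqs\frac12$. When $\nu>0$ the theorem follows from Proposition~\ref{p:apriori}, because $\rho(x,y)\leqs|x-y|+\sqrt\nu$. From now on we mark these solutions with a subscript $\nu$.

By Lemma~\ref{l:stable}, as $\nu\to0$ the functions $u_\nu$ converge in $C([0,T],L^2)$ to a limit $u$. This convergence is enough to pass to the limit in the weak form of \eqref{e:ns}--\eqref{e:div}, so $u$ solves the Euler equations with initial data $u_0$. For each $t$ we have $\omega_\nu(t)\to\omega(t)$ weak-$*$ in $L^\infty$, and hence $\norm{\omega(t)}_\infty\leqs2$.

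Although $F$ is quadratic in $\omega$, its two factors depend on different variables. Testing against functions of the form $f(x)f'(y)$, whose span is dense in $L^1(\T^3\times\T^3)$, we see that $F_\nu(t)\to F(t)$ weak-$*$ in $L^\infty(\T^3\times\T^3)$. Thus \eqref{e:boot} gives $|F(x,y,t)|\leqs M|x-y|^{\beta(t)}$ almost everywhere, which is \eqref{e:persist} for $\nu=0$.
\end{proof}

We conclude this section with the convergence of the vorticity. In contrast with the planar case, the enstrophy balance now contains a cubic term. We handle it using the tail estimate \eqref{e:tail}.

\begin{proof}[Proof of Proposition~\ref{p:limit}]
We again assume \eqref{e:normal}. Inequality \eqref{e:rate} is then Lemma~\ref{l:stable} with $\nu'=0$. Since the vorticities are uniformly bounded, it only remains to show that $D_\nu(t)=\norm{\omega_\nu(t)-\omega(t)}_2^2$ tends to zero uniformly on $[0,T]$.

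The bounded function $\omega$ solves $\del_t\omega+(u\cdot\grad)\omega=S$, where $u\in L^\infty_tH^1$ is divergence free and $S\in L^\infty_tL^2$. By the renormalization theorem of DiPerna and Lions~\cite{dl}, such a solution lies in $C([0,T],L^2)$ and satisfies
\begin{equation*}
\norm{\omega(t)}_2^2=\norm{\omega_0}_2^2+2\int_0^t\!\!\int_{\T^3}\omega\cdot S.
\end{equation*}
The same relation holds for $\omega_\nu$ and $S_\nu$, with $\leqs$ in place of equality. Further, the set $\{\omega(t):0\leqs t\leqs T\}$ is compact in $L^2$, while $\omega_\nu-\omega$ is bounded in $L^2$ and tends to zero in $C([0,T],H^{-1})$. So $\int(\omega_\nu-\omega)\cdot\omega\to0$ uniformly in time, and hence
\begin{equation}
\label{e:defect} D_\nu(t)\leqs o(1)+2\int_0^t\!\!\int_{\T^3}\left(\omega_\nu\cdot S_\nu-\omega\cdot S\right).
\end{equation}
Here and below $o(1)$ denotes a quantity which tends to zero with $\nu$, uniformly in $t$.

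Fix $J\geqs1$, and let $G$ and $G^\nu$ be the matrices $G_J$ associated to $u$ and $u_\nu$. Let $\ell$ and $\Phi_s$ be as in section~\ref{s:ns}. We apply \eqref{e:tail} to $u_\nu$, and Corollary~\ref{c:dir} (with $\ell=0$ and $x=y$, summed over $j\geqs J$) to $u$. Since $\beta\geqs\alpha/2$, this shows that at time $s$
\begin{equation*}
\norm{S_\nu-G^\nu\omega_\nu}_\infty+\norm{S-G\omega}_\infty\leqs C\alpha\inv2^{-J\alpha/2}+C\Phi_s(\ell).
\end{equation*}
Note that $\int_0^T\Phi_s(\ell)\,ds=o(1)$. For the low frequencies we write
\begin{multline*}
\omega_\nu\cdot G^\nu\omega_\nu-\omega\cdot G\omega=\omega_\nu\cdot(G^\nu-G)\omega_\nu+(\omega_\nu-\omega)\cdot(G+G\transpose)\omega\\
+(\omega_\nu-\omega)\cdot G(\omega_\nu-\omega).
\end{multline*}
Only finitely many Fourier modes enter $G^\nu$, so $G^\nu\to G$ uniformly and the first term contributes $o(1)$ to \eqref{e:defect}. So does the second, by weak convergence at each time and dominated convergence. The third is at most $CJ|\omega_\nu-\omega|^2$. Altogether, for an absolute constant $C_4$,
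\begin{equation*}
D_\nu(t)\leqs o(1)+C\alpha\inv2^{-J\alpha/2}+C_4J\int_0^tD_\nu.
\end{equation*}
Since $T=c_0\alpha$, Gronwall's lemma gives
\begin{equation*}
\limsup_{\nu\to0}\sup_{0\leqs t\leqs T}D_\nu(t)\leqs C\alpha\inv\exp\left(J\alpha\left(C_4c_0-\tfrac12\log2\right)\right).
\end{equation*}
We decrease $c_0$ one last time so that $C_4c_0<\frac12\log2$, and let $J\to\infty$.
\end{proof}

\section{Necessity of the H\"older condition.}\label{s:sharp}

In this section we prove Theorem~\ref{t:sharp}. We use flows independent of $x_3$, in which the vertical velocity is carried passively by a planar solution. This is a well known source of counterexamples (see \cite{bt,em}). The point here is to choose the vertical velocity so that the vorticity is initially as well aligned as $\mu$ demands.

The planar solution is that of Bahouri and Chemin~\cite{bc}. Let $\zeta$ be the function on $\T^2$ which equals $\operatorname{sgn}(x_1x_2)$ on $(-\frac12,\frac12)^2$. Let $\psi$ be the mean zero solution of $-\lap\psi=\zeta$, and set $v=(\del_2\psi,-\del_1\psi)$. The function $\psi$ is odd in each variable, and so vanishes on the lines across which $\zeta$ jumps. Hence $v$ is tangent to these lines, and is a steady solution of the Euler equations with vorticity $\zeta$. Being log-Lipschitz, $v$ has a unique flow, which we denote by $X=(X^1,X^2)$.

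\begin{lemma}\label{l:bc}
For each $T>0$ there is a constant $C_T$ such that for all small $r>0$
\begin{equation*}
0<X_T^2(r,r)\leqs C_T\,r^{2-\exp(-2T/\pi)}.
\end{equation*}
\end{lemma}
\begin{proof}
In the first quadrant write $z=x_1+ix_2=|x|e^{i\theta}$, and let
\begin{equation*}
\psi_0=-\tfrac1\pi\operatorname{Im}(z^2\log z)-\tfrac12x_2^2.
\end{equation*}
Then $-\lap\psi_0=1$, and $\psi_0$ vanishes on both axes. By reflection, $\psi-\psi_0$ extends to a harmonic function near the origin which is odd in each variable. Its derivatives in $x_1$ and $x_2$ are therefore $O(x_2)$ and $O(x_1)$ respectively. Next we compute
\begin{align*}
\del_1\psi_0&=\tfrac2\pi x_2\log\tfrac1{|x|}-\tfrac2\pi x_1\theta-\tfrac1\pi x_2\\
\del_2\psi_0&=\tfrac2\pi x_1\log\tfrac1{|x|}-\tfrac2\pi x_2\left(\tfrac\pi2-\theta\right)-\tfrac1\pi x_1,
\end{align*}
and note that $x_1\theta\leqs x_2$ and $x_2(\frac\pi2-\theta)\leqs x_1$. Thus for a small fixed $r_0$, in the region $0<x_2\leqs x_1\leqs r_0$ we have
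\begin{equation*}
\frac{v_1}{x_1}=\frac2\pi\log\frac1{x_1}+O(1)>0\qquad\text{and}\qquad\frac{v_2}{x_2}=-\frac2\pi\log\frac1{x_1}+O(1)<0.
\end{equation*}

The trajectory starting at $(r,r)$ stays in this region until $X^1$ reaches $r_0$. During this time $\lambda=\log(1/X^1)$ satisfies $\lambda'=-\frac2\pi\lambda+O(1)$, and so
\begin{equation*}
\lambda(t)=e^{-2t/\pi}\log\frac1r+O(1).
\end{equation*}
In particular, for small $r$ the trajectory remains in the region up to time $T$. Since $\log(X^1X^2)$ has a bounded derivative there, $X_T^2\leqs C_T\,r^2e^{\lambda(T)}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sharp}]
Choose positive numbers $r_n$ with $r_1\leqs\frac14$, $r_{n+1}\leqs r_n/4$ and $\log\mu(r_n)/\log r_n\to a$. Let $p_n=(r_n,r_n)$, and let $\chi$ be a smooth function on $\R^2$, supported in the disc of radius $\frac12$ about the origin, with $\chi(0)=1$. For a small $\varepsilon>0$ we define
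\begin{equation*}
w_0(x)=\varepsilon\sum_{n\geqs1}r_n\,\mu(r_n)\,\chi\left(\frac{x-p_n}{r_n}\right),
\end{equation*}
extend it periodically, and set $u_0=(v_1,v_2,w_0)$. This field is independent of $x_3$ and divergence free.

The terms of the sum have disjoint supports, on which $\zeta=1$. Hence
\begin{equation*}
\omega_0=\zeta Z,\qquad\text{where }Z=(\del_2w_0,-\del_1w_0,1).
\end{equation*}
As $\mu$ is increasing and concave, the gradient of the $n^\text{th}$ term changes between $x$ and $y$ by at most
\begin{equation*}
C\varepsilon\mu(r_n)\min\{1,|x-y|/r_n\}\leqs C\varepsilon\mu(|x-y|).
\end{equation*}
At most two values of $n$ contribute, so $|Z(x)-Z(y)|\leqs C\varepsilon\mu(|x-y|)$. By \eqref{e:fZ}, the required bounds on $\omega_0$ hold once $\varepsilon$ is small.

Now suppose $u$ is a bounded vorticity solution of the Euler equations on $[0,T]$ with this initial data. Its translates in $x_3$ are also solutions, so by uniqueness $u$ is independent of $x_3$. Then $(u_1,u_2,0)$ is itself a bounded vorticity solution, and by uniqueness again $(u_1,u_2)=v$. Thus $w=u_3$ satisfies $\del_tw+v\cdot\grad w=0$. Moreover $w$ is Lipschitz, because $|\grad w|=|(\omega_1,\omega_2)|$.

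It follows that $w$ is constant along the trajectories of $v$. (Mollifying the equation in space produces an error which tends to zero uniformly, since $v$ is continuous and $\grad w$ is bounded.) In particular $w$ vanishes at all times on the invariant line $x_2=0$. So for large $n$, Lemma~\ref{l:bc} gives
\begin{equation*}
\varepsilon r_n\mu(r_n)=w(X_T(p_n),T)\leqs\norm{\omega(T)}_\infty X_T^2(p_n)\leqs C_T\norm{\omega(T)}_\infty\,r_n^{2-\exp(-2T/\pi)}.
\end{equation*}
Taking logarithms and letting $n\to\infty$ we find $a\geqs1-e^{-2T/\pi}$. That is, $T\leqs\frac\pi2\log\frac1{1-a}$, concluding the proof.
\end{proof}

\begin{rem*}
For the same data and any $T>\frac\pi2\log\frac1{1-a}$, the Navier-Stokes vorticities cannot stay uniformly bounded on $[0,T]$ along any sequence $\nu\to0$. If they did, the Arzel\`a-Ascoli theorem would produce a bounded vorticity solution of the Euler equations on $[0,T]$. Thus the H\"older condition is also needed for the viscous part of Theorem~\ref{t:exist}.
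\end{rem*}

\end{document}
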